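\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\UU}{\mathcal U}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\tF}{\tilde F}
\newcommand{\hF}{\hat F}
\newcommand{\tg}{\tilde g}
\newcommand{\hg}{\hat g}
\newcommand{\hga}{\hat\gamma}
\newcommand{\hpi}{\hat\pi}

\begin{document}

\title{One-Dimensional Models for the Breakdown of Invariant Circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a strongly dissipative family of annulus maps is modelled, near the critical line, by a single smooth family of circle maps. It follows that the invariant circles of all irrational rotation numbers break down on one smooth curve in the parameter plane. At breakdown each of them has the universal scaling of a critical circle map.

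In the Appendix we apply this to the dissipative standard map.
\end{abstract}
\maketitle

\section{Introduction}

A {\it critical circle map} is a smooth orientation-preserving homeomorphism of $\T=\mathbb R/\mathbb Z$ with a single critical point, which is cubic. The renormalization theory of these maps was proposed in \cite{FKS,ORSS} to explain a phenomenon of higher dimension: the destruction of an attracting invariant circle of a dissipative map. The conjecture was that such a map scales at breakdown like a critical circle map, even when it is invertible and has no critical point. For the dissipative standard map, Bohr, Bak and Jensen \cite{BBJ} found numerically a transition line in the parameter plane, along which the mode-locked intervals form a complete devil's staircase.

In dimension one the theory covers every irrational rotation number. Complex a priori bounds were proved by de Faria \cite{dF} for bounded type and by Yampolsky \cite{Y1} in general. They led to hyperbolicity of renormalization \cite{Y2} and to rigidity \cite{dFdM,KY,KT,GMM}.

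In dimension two, Rand \cite{R} studied the golden mean case under renormalization hypotheses. The closest earlier result is due to Gaidashev and Yampolsky \cite{GY}. For rotation numbers of bounded type they extend renormalization to analytic annulus maps close to critical circle maps, and prove that maps in the stable set have a critical invariant circle.

In this paper we treat all irrational rotation numbers, with one bound on the dissipation, in any dimension and in finite smoothness. We also show that the breakdown parameters lie on one smooth curve, and that no irrational circle survives beyond it.

Let $f_p$, $p=(t,\eps)$, be a $C^\infty$ family of degree one circle maps, defined in a neighborhood of $J\times\{0\}$, where $J$ is a compact interval. We assume that $f_{t,0}$ is a critical circle map with critical point $0$, that $\partial_tf>0$, and that $\partial_\eps\partial_xf(0)>0$. An example is
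\begin{equation}\label{arnold}
f_p(x)=x+t-\tfrac{1-\eps}{2\pi}\sin2\pi x .
\end{equation}
Let $\A$ be the product of $\T$ and the closed unit ball of $\mathbb R^d$, with coordinates $(x,y)$. We consider families $F_p:\A\to\A$ for which
\begin{equation}\label{close}
F_p(x,y)-(f_p(x),0)\ \text{ has $C^{r+1}$ norm at most $b$ in }(x,y,p).
\end{equation}
The {\it attractor} of $F_p$ is $\Lambda_p=\bigcap_kF_p^k(\A)$. Rotation numbers of orbits are measured in the coordinate $x$, and $\rho(g)$ is the rotation number of a circle homeomorphism $g$.

\begin{thm}\label{model}
Given $f$, $d$ and $r\ge7$, there is $\eps_0>0$ such that for every $\tau>0$ there is $b>0$ with the following property. To each family satisfying (\ref{close}) corresponds a family of circle maps $g_p$, $p\in P=J\times[-\eps_0,\eps_0]$, which is $\tau$-close to $f_p$ in the $C^r$ norm in $(x,p)$, such that:
\begin{enumerate}
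\item If $g_p$ is a homeomorphism, every orbit of $F_p$ has rotation number $\rho(g_p)$.
\item If $g_p$ is a diffeomorphism and $\rho(g_p)$ is irrational, then $\Lambda_p$ is a normally hyperbolic $C^r$ circle, on which $F_p$ is $C^r$ conjugate to $g_p$.
\item If $g_p$ has a critical point $c$, is a homeomorphism, and $\rho(g_p)$ is irrational, then there is a homeomorphism $H:\T\to\Lambda_p$ with $F_p\circ H=H\circ g_p$ and
$$H(u)=H(c)+(u-c)w+O(|u-c|^2),\qquad w\ne0 .$$
If $F_p$ is a local diffeomorphism, $\Lambda_p$ is not a $C^1$ curve.
\item Suppose $g_p$ is not a homeomorphism. If all orbits in a compact forward invariant set containing a non-contractible loop have the same rotation number, then this number is rational.
\end{enumerate}
\end{thm}

By an {\it irrational circle} we mean a non-contractible simple closed curve which $F_p$ maps homeomorphically onto itself with an irrational rotation number.

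\begin{thm}\label{line}
For small $b$ there is a $C^{r-2}$ function $\eps_c:J\to(-\eps_0,\eps_0)$ such that for $p\in P$:
\begin{enumerate}
\item For $\eps\ge\eps_c(t)$ all orbits of $F_p$ have the same rotation number, and when it is irrational, $\Lambda_p$ is an irrational circle. For $\eps<\eps_c(t)$ there are no irrational circles.
\item On the curve $\eps=\eps_c(t)$ the rotation number is a continuous non-decreasing function of $t$, taking each irrational value at most once. The set of $t$ where it is irrational has Hausdorff dimension less than one, and so has measure zero.
\item Let $p$ be a point of this curve with irrational rotation number $\omega$, and let $q_n$ be the denominators of the convergents of $\omega$. There is $z_0\in\Lambda_p$ such that, for any $C^\infty$ critical circle map $f$ with critical point $0$ and $\rho(f)=\omega$, the ratios
$$\operatorname{dist}(F_p^{q_n}(z_0),z_0)\big/\operatorname{dist}(f^{q_n}(0),0)$$
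converge exponentially fast to a positive limit.
\end{enumerate}
\end{thm}

The reason why no arithmetic condition appears is the following consequence of the real bounds. For a critical circle map with {\it any} irrational rotation number,
\begin{equation}\label{key}
\text{the return time to the $\delta$-neighborhood of the critical point exceeds }\delta^{-\kappa},
\end{equation}
with a fixed $\kappa>0$. During this time $F$ contracts areas by a factor which beats every power of $\delta$. We use this to correct a circle map at smaller and smaller scales. The corrections are so small that it stays close to $f$, so (\ref{key}) remains available at each step. The proof is outlined in \S\ref{outline}.

Playing slow recurrence against dissipation goes back to Benedicks and Carleson \cite{BC}. The fast collapse of return maps to dimension one is familiar from H\'enon renormalization \cite{CLM,CLPY}. The gluing over parameters is in the spirit of P\"oschel \cite{Po}, and \S\ref{fold} adapts the upper and lower maps of the one-dimensional theory \cite{Bo}. The method needs $b$ to be small, and says nothing about moderate dissipation.

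\section{Preliminaries}

\subsection{Notation}
All maps between $\T$ and $\A$ have degree one, and we pass to their lifts freely. Juxtaposition means composition, and $D$ is the derivative in the phase variables. The letter $C$ stands for constants depending only on $f$, $r$ and $d$.

Our maps depend on $p$. The {\it norm} $\|\Phi\|$ is the maximum of $2$ and the essential suprema of the derivatives of orders $1,\dots,r+1$, in the phase variables and in $p$. We use the following standard consequences of the chain rule and of interpolation.
\begin{itemize}
\item[(N1)] Let $\|\Phi\|,\|\Psi\|\le M$. Then $\|\Phi\Psi\|\le M^C$. If $\Phi$ is a circle map with $D\Phi\ge1/M$, then $\|\Phi^{-1}\|\le M^C$. If $|D\Phi|\le C_0$, $C_0\ge2$, then $\|\Phi^j\|\le(MC_0^j)^C$.
\item[(N2)] Let $|\phi|\le\delta\le1$ and $\|\phi\|\le M$ on a product of balls of radii at least $1/M$. Then the derivatives of $\phi$ of order $i\le r$ are at most $\delta^{1-i/(r+1)}M^C$.
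\end{itemize}

We also need three facts about rotation numbers. If $g$ is a homeomorphism and $|u_{j+1}-g(u_j)|\le a$, then the limit points of $u_j/j$ lie in $[\rho(g-a),\rho(g+a)]$. If $g$ is conjugate to an irrational rotation and $h\ge g$ is a different homeomorphism, then $\rho(h)>\rho(g)$. If all orbits in a compact forward invariant set have the same rotation number, then the limit defining it is uniform on this set; this follows from the ergodic theorem.

\subsection{Nearly critical maps}
Fix a small $C^4$ neighborhood $\UU$ of $\{f_{t,0}:t\in J\}$. For $g\in\UU$ the function $Dg$ attains its minimum $m=m(g)$ at a single point $c=c(g)$, and
\begin{equation}\label{quad}
\kappa_0|u-c|^2\le Dg(u)-m\le C|u-c|^2
\end{equation}
with a fixed $\kappa_0>0$. The map $g$ is a diffeomorphism if $m>0$, a critical circle map if $m=0$, and is not monotone if $m<0$. For small $|m|$,
$$g^\flat(u)=g(u)-\tfrac m{2\pi}\sin2\pi(u-c)$$
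is a critical circle map with critical point $c$.

Let $I_n=[c,g^{q_n}(c)]$ be the intervals of closest return, with $|I_{-1}|=1$.

\begin{thm}[Herman, \'Swi\c atek \cite{H,Sw,Pe}]\label{real}
If $g\in\UU$ is critical and $\rho(g)$ is irrational, then $|I_{n+1}|\ge|I_n|/C$ for all $n\ge-1$.
\end{thm}

We recall why the constant is uniform. \'Swi\c atek's cross-ratio inequality holds uniformly on $\UU$, since the Schwarzian derivative is negative in a fixed neighborhood of $c$, $\log Dg$ has bounded variation outside it, and (\ref{quad}) holds. From this inequality alone, Herman's argument shows that $d_n(u)=\operatorname{dist}(g^{q_n}u,u)$ is commensurable with $d_n(g^{q_n}u)$. A degenerate cross-ratio then gives $Dg^j(u)\le Cd_n(g^ju)/d_n(u)$ for $j\le q_{n+1}$. With (\ref{quad}) this yields $Dg^{q_{n+1}}\le C|I_{n+1}|^2/|I_n|^2$ on $I_{n+1}$. The image of $I_{n+1}$ is commensurable with $I_{n+1}$, and the bound follows.

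\begin{lem}\label{recur}
There are $\kappa\in(0,1)$ and $\delta_*>0$ such that for $g$ as in Theorem \ref{real} and $\delta\le\delta_*$, no orbit visits $\{|u-c|<4\delta\}$ twice within $\delta^{-\kappa}$ steps.
\end{lem}
\begin{proof}
By Theorem \ref{real} this interval lies in $I_n\cup I_{n+1}$ for some $n\ge C^{-1}\log(1/\delta)$. The return time to $I_n\cup I_{n+1}$ is at least $q_n\ge2^{(n-1)/2}$.
\end{proof}

By a theorem of Yoccoz \cite{Yo}, such a map $g$ is conjugate to a rotation. For Theorem \ref{line}(3) only, we need the following.

\begin{thm}[Guarino, Martens, de Melo \cite{GMM}]\label{rigid}
Let two circle homeomorphisms with the same irrational rotation number be $C^4$, each with a single critical point, near which it is a constant plus the cube of a $C^4$ diffeomorphism. Then the conjugacy matching the critical points is a $C^1$ diffeomorphism. It is $C^{1+\alpha}$ at the critical point, for a universal $\alpha>0$.
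\end{thm}

\subsection{Invariant curves}
The next lemma is the usual graph transform \cite{HPS}, with polynomial control of the constants.

\begin{lem}\label{graph}
There is $L=L(r,d)$ with the following property. Let $\Phi:\A\to\A$, $\ga:\T\to\A$, $\pi:\A\to\T$, a circle diffeomorphism $G$ and its inverse have norms at most $M$. Suppose that $\pi\ga=\id$ and $|\Phi-\ga G\pi|\le\delta\le M^{-L}$. Then $\bigcap_k\Phi^k(\A)=\hga(\T)$, where
$$\pi\hga=\id,\qquad\|\hga\|\le M^C,\qquad|\hga-\ga|\le\delta M^C .$$
The function $e(z)=|z-\hga\pi z|$ satisfies $e(\Phi z)\le M^C\min\{\delta,\ \delta^{1/2}e(z)\}$.
\end{lem}
\begin{proof}
The functions $E=\Phi-\ga\pi\Phi$ and $\pi\Phi-G\pi$ are at most $\delta M^C$. By (N2) their first derivatives are at most $\delta^{1/2}M^C$. Consider curves $\zeta$ with $\pi\zeta=\id$ and $\operatorname{Lip}(\zeta-\ga)\le1$. For these, $G_\zeta=\pi\Phi\zeta$ is close to $G$ in the Lipschitz norm, so it has a $2M$-Lipschitz inverse. Put
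$$\Gamma\zeta=\Phi\zeta G_\zeta^{-1}=\ga+E\zeta G_\zeta^{-1}.$$
Since $DE$ is small, $\Gamma$ preserves this class of curves and contracts the uniform distance by $\delta^{1/2}M^C$. Let $\hga$ be its fixed point.

In a derivative of $\Gamma\zeta$ of order $i$, every term containing a derivative of $\zeta$ of order $i$ carries the factor $DE$. So for large $L$, the size of the $i$-th derivatives of $\Gamma\zeta$ is at most half of that for $\zeta$, plus a polynomial in $M$ and the lower derivatives of $\zeta$. Induction on $i$ gives $\|\Gamma^k\ga\|\le M^C$ for all $k$, and hence $\|\hga\|\le M^C$.

Finally, $w=\hga-\ga$ satisfies $|w|\le\delta M^C$ and $|Dw|\le\delta^{1/2}M^C$. We have $e(\Phi z)=|E(z)-w(\pi\Phi z)|$, and this vanishes at the point $\hga\pi z$. Both bounds on $e$ follow, and so does the description of $\bigcap\Phi^k(\A)$.
\end{proof}

\section{Outline of the proof}\label{outline}

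\subsection{Scales}
Set
$$T_n=N^nT_0,\qquad\la_n=e^{-BT_n},\qquad\delta_n=(2T_{n+1})^{-1/\kappa},\qquad\eta=b^{1/3}.$$
We may assume that $\tau$ is small. We choose in turn a large even $N\ge14$, a large $B$, a large integer $T_0$, a small $\eps_0$, and last of all a small $b$. Then $\la_n$ is much smaller than $\delta_n^{100}$.

The constant in $O(T_n)$ may depend on all these choices except $b$, and does not depend on $n$. At level $n$ a quantity is {\it negligible} if it is at most $\eta^{aT_n}e^{O(T_n)}$, where $a>0$ depends only on $r$. We write $X\approx Y$ if $X-Y$ is negligible.

As $b$ is chosen last, a negligible quantity is smaller than any prescribed power of $\la_{n+1}$. A sum over $n$ of such quantities tends to zero with $b$. By (N2), if two maps have norms $e^{O(T_n)}$ and $X\approx Y$ on balls of radius $e^{-O(T_n)}$, then the same holds for their derivatives up to order $r$.

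\subsection{Models}
At level $n$ we change $F$ near its would-be critical point, so that it acquires a smooth invariant circle $\ga$. A map $\pi$ projects $\A$ to this circle, approximately along stable leaves. The circle map we are after is $\pi F\ga$, formed with the {\it unchanged} $F$.

\begin{defn}
A {\it model of level $n$} consists of a map $\tF=F+(s,0)$, where $s:\A\to\mathbb R$, maps $\ga:\T\to\A$ and $\pi:\A\to\T$, and a circle diffeomorphism $\tg$, subject to the conditions below. We write $T=T_n$, $\la=\la_n$,
$$g_n=\pi F\ga,\qquad c=c_n=c(g_n),\qquad m=m_n=m(g_n),\qquad v=F\ga(c),$$
$$U=\{|u-c|<\delta_n\},\qquad W=\{|z-v|<\delta_n^4\},\qquad Z=\{|Fz-v|\le\la^{1/2}\}.$$
\begin{itemize}
\item[(M1)] $\pi\ga=\id$, \ $\tF\ga=\ga\tg$, \ $\bigcap_k\tF^k(\A)=\ga(\T)$, and $|\tF^T-\ga\tg^T\pi|\le\eta^T$.
\item[(M2)] The norms of $\tF,\ga,\pi,\tg,\tg^{-T}$ are at most $e^{KT}$, where $K$ does not depend on $n$ or $b$.
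\item[(M3)] $C^{-1}(|u-c|^2+\la^2)\le D\tg\le C$. Also $|s|\le C\la^3$, $|Ds|\le1$, and $s=0$ outside $Z$. If $m\ge\la^2$, then $s\equiv0$.
\item[(M4)] The $C^r$ norms of $g_n-f$, of $\ga-(u,0)$ on $U$, and of $\pi-x$ on $W$ are at most $\tau$.
\end{itemize}
\end{defn}

By (M1), $\ga\tg^T\pi\tF\approx\tF^{T+1}\approx\ga\tg^{T+1}\pi$. Applying $\tg^{-T}\pi$ we get
\begin{equation}\label{semi}
\pi\tF\approx\tg\pi .
\end{equation}
On $Z$ both $F$ and $\tF$ take values in $W$, where $\pi$ is $2$-Lipschitz. Therefore
\begin{equation}\label{cube}
|\pi F-\pi\tF|\le C\la^3,\qquad|g_n-\tg|\le C\la^3 .
\end{equation}

Call a parameter {\it admissible} if $|m|\le3\la^2$ and there is a critical map $g'\in\UU$ with irrational rotation number such that $|g'-g_n|\le C\la^2$ and $|c(g')-c|\le C\la^2$.

\subsection{Main Lemma}
\begin{lem}\label{main}
Consider a model of level $n$ over admissible parameters. Let $\hF=F+(\hat s,0)$, where $|\hat s|\le C\la^3$, $|D\hat s|\le1$, $\|\hat s\|\le\la_{n+1}^{-C}$, and $\hat s=0$ outside $Z$. Suppose that $h=\pi\hF\ga$ satisfies
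\begin{equation}\label{hyp}
C^{-1}(|u-c|^2+\la_{n+1}^2)\le Dh\le C .
\end{equation}
Then there are $\hga,\hpi,\hg$ which, together with $\hF$, satisfy (M1) and (M2) at level $n+1$. Moreover,
\begin{equation}\label{compare}
\hg\approx h,\qquad\hpi F\hga\approx g_n,\qquad\hga\approx\ga\text{ on }U,\qquad\hpi\approx\pi\text{ on }W,
\end{equation}
and $|\hga-\ga|\le\la^{1/7}$ everywhere. If $\hF=\tF=F$, then $\hga=\ga$ and $\hg=\tg$.
\end{lem}

The essential conclusion is $\hpi F\hga\approx g_n$. The norms of $\ga$ and $\pi$ grow from level to level, but the circle maps $g_n$ converge in $C^r$. Their limit is the map $g$ of Theorem \ref{model}.

\section{Proof of Lemma \ref{main}}\label{proofmain}

Write $S=T_{n+1}=NT$. The $y$-components of $F$, $\tF$ and $\hF$ coincide and have derivatives at most $Cb$. So these maps have derivatives bounded by $C$, and they multiply areas of parallelograms by at most $Cb$.

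\subsection{Returns to the critical zone}
\begin{lem}\label{returns}\
\begin{itemize}
\item[(a)] If $z\in Z$, then $|\pi z-c|\le C\la^{1/6}$, and $Fz,\tF z,\hF z\in W$.
\item[(b)] For $\delta_n\le\delta\le\delta_*$, no orbit of $g_n$, $\tg$ or $h$ visits $\{|u-c|<2\delta\}$ twice within $\delta^{-\kappa}$ steps.
\item[(c)] If $z\in W$ and $0\le j<2S$, then $F^jz\notin Z$, and $\pi F^jz\approx\tg^j\pi z=h^j\pi z$. The last point is at distance at least $2\delta_n$ from $c$.
\item[(d)] $Dh^j\ge\la_{n+1}^2e^{-CS}$ for $j\le S$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The three images lie within $2\la^{1/2}$ of $v$, and $\pi v=g_n(c)$. By (\ref{semi}) and (\ref{cube}), $\tg\pi z$ is within $C\la^{1/2}$ of $\tg(c)$. Now use (M3).

(b) During $2S$ steps the orbits of $g_n$ and $g'$ separate by at most $C^{2S+1}\la^2<\delta_n/2$, since $B$ is large. So the claim for $g_n$ follows from Lemma \ref{recur}. The three maps agree at $u$ unless $\ga(u)\in Z$. By (a) they agree for $|u-c|>C\la^{1/6}$. They therefore have the same image of $\{|u-c|<2\delta\}$, and the same first return times.

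(c) The point $\pi z$ is within $2\delta_n^4$ of $g_n(c)$, so it lies in $\tg(U)$. By (b) its first $2S$ iterates, starting with itself, stay $2\delta_n$ away from $c$. As long as the orbit of $z$ avoids $Z$ it is an orbit of $\tF$, and its projection follows $\tg$ by (\ref{semi}). By (a) it then cannot enter $Z$.

(d) Among $j$ consecutive points $u_i$ of an orbit, at most one lies in $U$. For $\delta_n\le\delta\le\delta_*$, at most $1+j\delta^\kappa$ lie within $\delta$ of $c$. Hence
$$\sum_{u_i\notin U}\log\frac1{|u_i-c|}\le j\log\frac1{\delta_*}+\int_{\delta_n}^{\delta_*}(1+j\delta^\kappa)\frac{d\delta}\delta\le CS,$$
and (\ref{hyp}) gives the claim.
\end{proof}

In particular, an orbit of $F$ or $\hF$ visits $Z$ at most once in $2S$ steps.

\subsection{The new curve}
We claim that
\begin{gather}
\pi\hF^j\ga\approx h^j\quad\text{for }j\le2T+1,\label{A}\\
|\hF^{2T}-\hF^T\ga\pi\hF^T|\le\eta^Te^{O(T)} .\label{B}
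\end{gather}
Up to its first visit to $Z$, the $\hF$-orbit of $\ga(u)$ is the image under $\ga$ of the $h$-orbit of $u$. At the next step its projection is given by $h$, by the definition of $h$. After that Lemma \ref{returns}(c) applies. This proves (\ref{A}).

To prove (\ref{B}), take $z\in\A$ and put $z'=\hF^Tz$, $u=\pi z'$. Suppose first that $z,\dots,\hF^{T-1}z$ avoid $Z$. Then $z'=\tF^Tz$, so $|z'-\ga(u)|\le\eta^Te^{O(T)}$ by (M1), and we apply $\hF^T$. Otherwise Lemma \ref{returns}(c) shows that the next $T$ points of the orbit avoid $Z$, and that $\tg^ju\notin U$ for $j<T$. Then $\hF^T$ agrees with $\tF^T$ at both $z'$ and $\ga(u)$. By (M1), $\tF^Tz'$ is within $\eta^T$ of $\ga\tg^Tu=\tF^T\ga(u)$. This proves (\ref{B}).

Now put
$$\Phi=\hF^{2T},\qquad\alpha=\hF^T\ga,\qquad\pi'=h^{-T}\pi\hF^T .$$
By (N1) and Lemma \ref{returns}(d) these maps have norms $e^{O(T)}$. By (\ref{A}), $\pi'\alpha\approx h^T$, so $\pi'\alpha$ is a diffeomorphism with $D(\pi'\alpha)\ge\frac12Dh^T$. Let
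$$\ga'=\alpha(\pi'\alpha)^{-1}\approx\alpha h^{-T},\qquad G=\pi'\alpha h^T\approx h^{2T}.$$
Then $\pi'\ga'=\id$ and $\ga'G\pi'=\hF^T\ga\pi\hF^T$. By (\ref{B}), Lemma \ref{graph} applies to $\Phi,\ga',\pi',G$. It gives a curve $\hga\approx\ga'$ with $\pi'\hga=\id$.

The image of $\hga$ is $\bigcap_k\hF^k(\A)$, so it is invariant under $\hF$. Thus $\hF\hga=\hga\hg$, where by (\ref{A})
$$\hg=\pi'\hF\hga\approx h^{-T}\pi\hF^{2T+1}\ga h^{-T}\approx h .$$
It follows that $\hg$ is a diffeomorphism with $D\hg\le C$, and that $D\hg^j\ge\frac12Dh^j$ for $j\le S$.

\subsection{The new projection}
Let $e(z)=|z-\hga\pi'z|$. We first show that the attraction to $\hga$ has the full rate required in (M1).

Write $z=\hga(u)+w$, where $u=\pi'z$. Then $\Phi z=\Phi\hga(u)+D\Phi\cdot w$ up to an error $e^{O(T)}|w|^2$. The vector $D\Phi\cdot D\hga(u)$ is tangent to the curve. Its length is at least $e^{-O(T)}$, since $D\pi'$ sends it to $D\hg^{2T}(u)$. As $D\Phi$ multiplies areas by at most $(Cb)^{2T}$, the component of $D\Phi\cdot w$ orthogonal to this vector is at most $b^{2T}e^{O(T)}|w|$. The function $e$ vanishes on the curve and is $e^{O(T)}$-Lipschitz. Therefore
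$$e(\Phi z)\le e^{O(T)}\big(\eta^{6T}e(z)+e(z)^2\big).$$
Also $e(\Phi z)\le\eta^Te^{O(T)}$ by Lemma \ref{graph}. For small $b$ we obtain $e(\Phi^kz)\le\eta^{a_kT}$, where
$$a_1=\tfrac34,\qquad a_{k+1}=\min\{a_k+6,\,2a_k\}-\tfrac14 .$$
We have $a_k\ge5(k-4)$, so $a_{N/2}\ge N$. Hence $e(\hF^Sz)\le\eta^S$ for every $z$. Define
$$\hpi=\hg^{-S}\pi'\hF^S .$$
Then $\hpi\hga=\id$ and $\hga\hg^S\hpi=\hga\pi'\hF^S$, which gives (M1) at level $n+1$. Iterating $\pi'\Phi\approx G\pi'\approx\hg^{2T}\pi'$, we see that $\hpi\approx\pi'$.

We turn to (M2). Choose $K_0$, depending on $N$ and $B$ but not on $K$, so that $e^{K_0T}$ bounds $\la_{n+1}^{-C}e^{CS}$. The new maps were obtained by a fixed number of operations of the kinds listed in (N1), and one use of Lemma \ref{graph}. Each iterated map has derivative at most $C$. Each inverted map has derivative at least $e^{-K_0T}$. So all new norms are at most $(e^{KT}e^{K_0T})^C$, with $C$ independent of $N$, $B$ and $K$. This is at most $e^{KS}$, provided $N\ge2C$ and $K\ge K_0$.

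\subsection{Comparison with the old model}
Let $u\in\T$. If none of the points $\ga(h^{-j}u)$, $1\le j\le T$, lies in $Z$, then $\alpha h^{-T}(u)=\ga(u)$. By Lemma \ref{returns}(a),(b) this is so for $u\in U$. Thus $\hga\approx\ga$ on $U$.

Otherwise $u=h^j(u_0)$ with $\ga(u_0)\in Z$. Put $u_1=\tg^{-1}h(u_0)$. Then
$$\alpha h^{-T}(u)=\tF^{j-1}(\hF\ga u_0),\qquad\ga(u)=\tF^{j-1}(\tF\ga u_1).$$
Both $u_0$ and $u_1$ are within $C\la^{1/6}$ of $c$, so by (M4) both points in parentheses are within $C\la^{1/6}$ of $v$. As $B$ is large, $C^T\la^{1/6}\ll\la^{1/7}$. Hence $|\hga-\ga|\le\la^{1/7}$.

On $W$, Lemma \ref{returns}(c) gives $\pi\hF^T\approx h^T\pi$. So $\hpi\approx\pi'\approx\pi$ there.

These two comparisons give $\hpi F\hga(u)\approx g_n(u)$ for $|u-c|\le\delta_n^5$. For other $u$ we have $\ga(u)\notin Z$, by Lemma \ref{returns}(a). Also $\hga(u)\notin Z$. Indeed, otherwise $h(u)\approx\hpi\hF\hga(u)\approx\pi\hF\hga(u)$ would be within $C\la^{1/2}$ of $h(c)$, against (\ref{hyp}). So for these $u$,
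$$\hpi F\hga(u)=\hg(u)\approx h(u)=g_n(u).$$

Finally, if $\hF=\tF=F$, then $h=\tg$ and $\pi'\ga=\id$. The curves $\ga$ and $\hga$ have the same image, so they coincide. Lemma \ref{main} is proved.\qed

\section{Proofs of the theorems}

\subsection{Inductive argument}
Choose an odd smooth function $\sigma$ supported in $[-1,1]$, and $0<\kappa_1<1/4$, such that
$$\sigma'(X)+\kappa_0X^2/2\ge3\kappa_1\quad\text{for all }X\in\mathbb R .$$
A small multiple of $X$ times a cutoff will do. Put $Q_{-1}=P$. We shall define sets $Q_n\subset Q_{n-1}$, and a model of level $n$ over the $\la_n^3$-neighborhood $P_n$ of $Q_{n-1}$.

{\it Level zero.} Take $\eps_0$ so small that $|m(f_p)|\le\kappa_1\la_0^2/4$ and $|c(f_p)|\le\la_0^2$ on $P_0$. Let $s=\la_0^3\sigma(x/\la_0)$. Then $G=f+s$ is a diffeomorphism satisfying the derivative bounds of (M3). Apply Lemma \ref{graph} to $\Phi=\tF$, the curve $(u,0)$ and the projection $x$, with $\delta=Cb$. It gives an invariant curve $\ga$. Put $\tg=x\tF\ga$ and $\pi=\tg^{-T_0}x\tF^{T_0}$.

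The last estimate of that lemma gives (M1), since $b^{1/2}\ll\eta$. The norms are bounded independently of $b$, and we take $K$ large enough for (M2). As $b\to0$, the maps $\ga,\pi,g_0$ tend to $(u,0),x,f$ uniformly, and hence in $C^r$. So we have a model of level zero.

{\it The step.} Given the model of level $n$, let $Q_n$ be the set of $p\in Q_{n-1}$ such that
\begin{gather}
-\kappa_1\la_{n+1}^2/2\le m_n\le2\la_n^2,\label{Q1}\\
\rho(g_n^\flat+a)\text{ is irrational for some }|a|\le\la_n^2 .\label{Q2}
\end{gather}
By (M4), $g_n$, $c_n$, $m_n$ and $\ga(c_n)$ are uniformly Lipschitz in $p$. So all parameters of $P_{n+1}$ are admissible, and $m_n\ge-\kappa_1\hat\la^2$ there, where $\hat\la=\la_{n+1}$.

Let $(x_*,y_*)$ and $m_*$ be mollifications in $p$, at scale $\hat\la^4$, of $\ga(c_n)$ and $m_n$. Fix a cutoff $\chi$ on $\mathbb R^d$ equal to $1$ on the unit ball. Fix a smooth $\psi_0:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,3\kappa_1/2]$ and to $0$ on $[2/5,\infty)$. Put
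$$\hat s=\psi\,\hat\la^3\,\sigma\Big(\frac{x-x_*}{\hat\la}\Big)\,\chi\Big(\frac{y-y_*}{\hat\la}\Big),\qquad\psi=\psi_0(m_*/\hat\la^2).$$
Below, $o(1)$ denotes a quantity which is uniformly small when $\tau$ and $\la_0$ are small. By (M4), the map $h=\pi\hF\ga$ equals $g_n$ for $|u-c|\ge2\hat\la$, and elsewhere
$$Dh(u)=Dg_n(u)+\psi\hat\la^2\big(\sigma'((u-c)/\hat\la)+o(1)\big).$$
So $Dh\ge m_n+\kappa_0|u-c|^2/2+2\psi\kappa_1\hat\la^2$. If $\psi<1$, then $m_n\ge\kappa_1\hat\la^2$. In either case (\ref{hyp}) holds.

Lemma \ref{main} now gives a model of level $n+1$. Property (M3) follows from the form of $\hat s$, from (\ref{hyp}) and from (\ref{compare}). Its constants do not deteriorate, because $\hF$ is built afresh from $F$. The quantities in (M4) change by negligible amounts, by (\ref{compare}) and (N2). They therefore stay below $\tau$ for all $n$ if $b$ is small.

{\it The family $g$.} Choose functions $\chi_n(p)\in[0,1]$ of norm $e^{O(T_n)}$, equal to $1$ on $Q_n$ and supported in $P_{n+1}$. Set
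$$g=g_0+\sum_{n\ge0}\chi_n\,(g_{n+1}-g_n).$$
The $n$-th term is negligible at level $n$, together with its derivatives up to order $r$. So $g$ is $C^r$ and is $\tau$-close to $f$. For $p\in Q_{n-1}$ we have $g\approx g_n$ at level $n$.

\subsection{The four cases}\label{cases}
For $p\in Q_{n-1}$ we have $m_n\ge-\la_n^2$. If also $m_n\le2\la_n^2$, then (\ref{semi}) and (\ref{cube}) give
\begin{equation}\label{pseudo}
|\pi F-g_n^\flat\pi|\le\la_n^2,\qquad|g-g_n^\flat|\le\la_n^2 .
\end{equation}
Either $p$ lies in every $Q_n$, or $p\in Q_{n-1}\setminus Q_n$ for some $n$. This leaves four cases.

{\it I. $p\in Q_n$ for all $n$.} Then $g=\lim g_n$ is critical. By (\ref{pseudo}) and continuity of $\rho$, every orbit of $F$ has rotation number $\rho(g)$.

{\it II. $m_n>2\la_n^2$.} Then $\tF=F$ and $g_n=\tg$. If $p\in P_{n+1}$, then $\hF=F$ too, so $g_{n+1}=g_n$ by the last claim of Lemma \ref{main}, and $p\notin P_{n+2}$. Thus $g=\tg$ is a diffeomorphism. By (M1), $\Lambda_p=\ga(\T)$, and the $C^r$ embedding $\ga$ conjugates $g$ to $F$. All orbits have rotation number $\rho(g)$. If this number is irrational, the Lyapunov exponent along the circle is uniformly zero. Since $F$ contracts areas, the circle is then normally hyperbolic.

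{\it III. $m_n\le2\la_n^2$, and (\ref{Q2}) fails.} Then $\rho(g_n^\flat+a)$ is one rational number for all $|a|\le\la_n^2$. By (\ref{pseudo}), every orbit of $F$ and every orbit of $g$ has this rotation number.

{\it IV. $m_n<-\kappa_1\la_{n+1}^2/2$, and (\ref{Q2}) holds.} Then $m(g)<0$, so $g$ is not a homeomorphism.

This proves parts (1) and (2) of Theorem \ref{model}. Part (3) concerns only Case I. Part (4) is clear in Case III, so it remains to prove it in Case IV.

\subsection{The critical circle}
Assume Case I, with $\rho(g)$ irrational. Write $\ga_n,\tF_n,\tg_n$ for the data of level $n$, and $c=c(g)$. By Lemma \ref{main} the curves $\ga_n$ converge uniformly to a map $H$, and $|H-\ga_n|\le2\la_n^{1/7}$. Since $\tF_n\to F$ and $\tg_n\to g$, we have $FH=Hg$. In particular $H(\T)\subset\Lambda_p$.

Conversely, $|F^{T_n}-\tF_n^{T_n}|\le C^{T_n}\la_n^3\to0$. By (M1), the distance from each point of $\Lambda_p$ to $\ga_n(\T)$ tends to zero. Thus $\Lambda_p=H(\T)$.

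Use a coordinate in which $g$ is a rotation. If $H$ identifies two points differing by $a$, then by minimality $a$ is a period of $H$. A map of degree one has no non-trivial period. So $H$ is a homeomorphism onto $\Lambda_p$.

The differences $\ga_{n+1}-\ga_n$ are negligible in $C^2$ near $c$. Hence $w=\lim D\ga_n(c)$ exists and is close to $(1,0)$, and at level $n$ we have $H(c)\approx\ga_n(c)$ and $w\approx D\ga_n(c)$. For $\delta_{n+1}/2<|u-c|\le\delta_n/2$, (M4) gives
$$H(u)-H(c)=\ga_n(u)-\ga_n(c)+O(\la_n^{1/7})=(u-c)w+O(|u-c|^2).$$

For $|u-c|\le\delta_n^5$, Lemma \ref{returns}(c) and (M1) give $F^{T_n+1}\ga_n\approx\ga_n\tg_n^{T_n}g_n$. Differentiate this at $c$, where $Dg_n$ is negligible. We obtain
$$|DF^{T_n+1}(H(c))\,w|\le e^{-T_n}.$$
Suppose $F$ is a local diffeomorphism and $\Lambda_p$ is a $C^1$ curve. Then $F|\Lambda_p$ is a $C^1$ circle diffeomorphism with irrational rotation number, so its Lyapunov exponent is zero at every point. But $w$ is tangent to $\Lambda_p$, a contradiction. This proves part (3).

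\subsection{Beyond the critical line}\label{fold}
Assume Case IV, and freeze the parameter. It is admissible. Let $k=D^3g_n(c)/6$ and $\ell=\sqrt{-m_n/k}$, so that $\la_{n+1}/C\le\ell\le C\la_n$. In the coordinate $X=(u-c)/\ell$,
\begin{equation}\label{shape}
g_n(u)=g_n(c)+k\ell^3\big(X^3-X+o(1)\big)
\end{equation}
in the $C^1$ sense on $|X|\le2$.

{\it A model adapted to the fold.} Choose an odd smooth $\sigma_1$, supported in $[-1.1,1.1]$ and non-negative for $X\ge0$, such that $X^3-X+\sigma_1(X)$ has positive derivative. This is possible because $1.1^3>1.1$. With $(x_*,y_*)=\ga(c)$, put
$$\hat s=k\ell^3\,\sigma_1\Big(\frac{x-x_*}\ell\Big)\,\chi\Big(\frac{y-y_*}\ell\Big).$$
As before, (\ref{hyp}) holds. We apply Lemma \ref{main}, and use the notation of \S\ref{proofmain}.

Here we need an exact projection. Let
$$\pi^*=\lim_j\hg^{-2Tj}\pi'\Phi^j .$$
The function $\pi'\Phi-\hg^{2T}\pi'$ is negligible and vanishes on the curve $\hga$. By Lemma \ref{graph}, $e(\Phi^jz)\le(\eta^{T/2}e^{O(T)})^j$ for $j\ge1$. So the $j$-th increment of the sequence is at most $(\eta^{T/2}e^{O(T)})^{\max(j,1)}$, while its norm is at most $e^{O(T)(j+1)}$. By (N2) the limit exists in $C^1$, and $\pi^*\approx\pi'$ in $C^1$.

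Since $\pi'\hF-\hg\pi'$ also vanishes on the curve, $\pi^*\hF=\hg\pi^*$. Also $\pi^*\hga=\id$, and $\pi^*\approx\pi$ on $W$. In particular $\partial_x\pi^*>0$ on $W$.

{\it One step of $F$.} Let $z\in F^S(\A)$ and $u=\pi^*z$. If $z\in Z$, then $u\in U$, as in Lemma \ref{returns}(a). If $u\in U$, then by Lemma \ref{returns}(c) the $S$ predecessors of $z$ avoid $Z$. In that case $z\in\hF^S(\A)$, so $z\approx\hga(u)\approx\ga(u)$ and $\pi^*Fz\approx g_n(u)$.

Consequently $\hat s(z)=0$ unless $|X|<1.12$, where $u$ is taken modulo $1$. Also $\hat s(z)\le0$ if $X\le-0.1$. As $\pi^*$ increases with $x$ on $W$,
\begin{equation}\label{step1}
\pi^*Fz\ge\pi^*\hF z=\hg(u)\qquad\text{if }X\notin(-0.1,\,1.12).
\end{equation}
The function $X^3-X$ equals $0.384\ldots$ at $X=-1/\sqrt3$, and $0.284\ldots$ at $X=1.12$, where $\hg\approx g_n$. So by (\ref{shape}),
\begin{equation}\label{step2}
\pi^*Fz\ge\hg(c+1.12\ell)+0.05k\ell^3\qquad\text{if }X=-1/\sqrt3 .
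\end{equation}
Symmetric inequalities hold on the other side of $c$.

{\it Envelopes.} Let $Y$ be a compact forward invariant set on which all orbits have rotation number $\omega$. Let $\zeta:\mathbb R\to\mathbb R\times\mathbb R^d$ be the lift of a non-contractible loop in $Y$, oriented so that $x\to+\infty$. The set $\pi^*F^{S+j}\zeta((-\infty,0])$ is connected, so it is a half-line $(-\infty,a_j]$.

If $a_j$ satisfies the condition in (\ref{step1}), then $a_{j+1}\ge\hg(a_j)$. Otherwise the half-line contains the point $X=-1/\sqrt3$ just to the left of $a_j$, and (\ref{step2}) gives $a_{j+1}\ge\hg(a_j)+0.05k\ell^3$. Hence $a_{j+1}\ge h_+(a_j)$, for a circle homeomorphism $h_+\ge\hg$ with $h_+(c)>\hg(c)$.

Symmetrically, the left endpoints $a_j'$ of the half-lines $\pi^*F^{S+j}\zeta([0,\infty))$ satisfy $a_{j+1}'\le\hg(a_j')$. By uniform convergence on $Y$, both $a_j/j$ and $a_j'/j$ tend to $\omega$. Therefore
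$$\rho(h_+)\le\omega\le\rho(\hg)\le\rho(h_+).$$
If $\omega$ were irrational, $\hg$ would be conjugate to a rotation by Denjoy's theorem, and we would have $\rho(h_+)>\rho(\hg)$. So $\omega$ is rational. The proof of Theorem \ref{model} is complete.\qed

\subsection{Proof of Theorem \ref{line}}
The function $m(g_p)$ is $C^{r-2}$ and is $C^1$-close to $m(f_p)$. The latter vanishes for $\eps=0$ and has positive $\eps$-derivative. So $\{m(g_p)=0\}$ is the graph of a $C^{r-2}$ function $\eps_c$, which is $C^1$-small. The map $g_p$ is a homeomorphism exactly when $\eps\ge\eps_c(t)$. Part (1) now follows from Theorem \ref{model}.

Along the curve, conjugate $g_p$ by the rotation which moves its critical point to $0$. The result is a $C^{r-2}$ family of critical circle maps, $C^1$-close to $f_{t,0}$, and so strictly increasing in $t$. Its rotation number is continuous and monotone, and strictly monotone at irrational values. For such a family Graczyk and \'Swi\c atek \cite{GS} proved that the parameters with irrational rotation number form a set of dimension less than one. This is part (2).

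For part (3), let $\phi$ be the conjugacy from $f$ to $g_p$ given by Theorem \ref{rigid}. It applies because $g_p$ is $C^7$. Then $H\phi$ conjugates $f$ to $F_p|\Lambda_p$. With $z_0=H(c)$ we have
$$H\phi(u)=z_0+uw'+O(|u|^{1+\alpha}),\qquad w'\ne0,$$
where we may assume $\alpha\le1$. By the real bounds, $f^{q_n}(0)\to0$ exponentially fast, and the claim follows.\qed

\appendix
\section{Application to the dissipative standard map}

Consider the diffeomorphisms of the cylinder $\T\times\mathbb R$ given by
$$(x,y)\mapsto\Big(x+t+\beta y-\frac K{2\pi}\sin2\pi x,\ \ \beta y-\frac K{2\pi}\sin2\pi x\Big).$$
They have constant Jacobian $\beta$. This is the family studied in \cite{BBJ}.

\begin{cor}
There are $\eps_0,\beta_0>0$ such that for each $0<\beta<\beta_0$ there is a $C^5$ function $K_c(t)$, $t\in[-1,2]$, close to $1$, with the following properties for $|K-1|\le\eps_0$.
\begin{enumerate}
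\item For $K\le K_c(t)$ all orbits have the same rotation number. When it is irrational, the global attractor is a circle. This circle is $C^7$ if $K<K_c(t)$, and is not $C^1$ if $K=K_c(t)$.
\item Every irrational $\omega\in(0,1)$ occurs at exactly one point of the curve $K=K_c(t)$, and there the scaling law of Theorem \ref{line}(3) holds. At almost every point of the curve the rotation number is rational.
\item For $K>K_c(t)$ there are no irrational circles. On any path in this region, either all orbits at all parameters have one and the same rational rotation number, or at some parameter two orbits have different rotation numbers.
\end{enumerate}
\end{cor}
\begin{proof}
In the coordinate $\sqrt\beta\,y$ every orbit enters $\A$. There the family satisfies (\ref{close}) with $b=O(\sqrt\beta)$, where $f$ is the family (\ref{arnold}) and $\eps=1-K$. Theorems \ref{model} and \ref{line} with $r=7$ give everything but the last sentence.

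Suppose that at each parameter of a path above the curve all orbits have a common rotation number. By uniform convergence, this number depends continuously on the parameter. By Theorem \ref{model}(4) it is always rational. So it is constant.
\end{proof}

Thus the line $K=K_c(t)$ carries a complete devil's staircase, and resonances overlap immediately above it, as was observed in \cite{BBJ}.

\end{document}
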